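\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\HP}{\mathcal H^{n-2}\llcorner P}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\title[Ginzburg-Landau solutions with non-unique blow-down]{Entire solutions of the Ginzburg-Landau equation with non-unique blow-down}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given integers $n\ge 5$ and $d\ge 2$, we find an entire solution $u:\R^n\to\C$ of
\[
\Delta u+(1-|u|^2)u=0
\]
which has the natural energy growth $R^{n-2}\log R$ but no density at infinity. If $E(u,B_R)$ is its energy in the ball of radius $R$, then
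\[
\liminf_{R\to\infty}\frac{E(u,B_R)}{\pi\omega_{n-2}R^{n-2}\log R}=d,\qquad
\limsup_{R\to\infty}\frac{E(u,B_R)}{\pi\omega_{n-2}R^{n-2}\log R}=d^2 .
\]
Its blow-downs consist of one plane of codimension two, counted with every real multiplicity in $[d,d^2]$. We also find solutions whose blow-down is unique and is a plane of non-integer multiplicity. The value $10/3$ occurs in $\R^6$, and every rational number larger than $2$ occurs in some dimension. Hence the quantization at infinity which holds in the plane by the work of Brezis, Merle and Rivi\`ere does not extend to these dimensions. The solutions are equivariant under screw motions with irrational angles, and their multiplicities are determined by the Diophantine properties of the angles.
\end{abstract}

\maketitle

\section{Introduction}

We study the behavior at infinity of entire solutions $u:\R^n\to\C$ of the Ginzburg-Landau equation
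\begin{equation}\label{GL}
\Delta u+(1-|u|^2)u=0\quad\text{in }\R^n .
\end{equation}
They are the critical points of the energy
\[
E(u,\Omega)=\int_\Omega e(u),\qquad e(u)=\frac12|\nabla u|^2+\frac14(1-|u|^2)^2 .
\]
The planar vortex of degree one has energy $\pi\log R+O(1)$ in the disc of radius $R$. For this reason the size of a solution is measured by the ratio
\[
D(R)=\frac{E(u,B_R)}{\pi\omega_{n-2}R^{n-2}\log R},
\]
where $\omega_m$ is the volume of the unit ball of $\R^m$. One says that $u$ has \emph{natural growth} if $D(R)$ stays bounded as $R\to\infty$. The limit of $D(R)$, if there is one, is the \emph{density at infinity} of $u$.

\medskip
For $n=2$ this density always exists and is quantized. Natural growth implies that the potential energy is finite, and then Brezis-Merle-Rivi\`ere \cite{BMR} proved that
\[
\int_{\R^2}(1-|u|^2)^2=2\pi d^2,
\]
where $d\in\Z$ is the degree of $u$ at infinity. One also has $D(R)\to d^2$, see \cite{BMR,Sh}.

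For $n\ge3$ it is useful to record where the energy is located, by means of the measures
\begin{equation}\label{muR}
\mu_R[u](A)=\frac{E(u,RA)}{\pi R^{n-2}\log R},\qquad A\subset\R^n .
\end{equation}
We call \emph{blow-down} of $u$ any weak limit of $\mu_{R_i}[u]$ with $R_i\to\infty$. By the work of Lin-Rivi\`ere \cite{LR1,LR2} and Bethuel-Brezis-Orlandi \cite{BBO}, the blow-downs of a solution with natural growth are the weights of stationary rectifiable varifolds of codimension two. They play the role of the tangent cones at infinity of a minimal submanifold. There is however an important difference. The monotonicity formula for \eqref{GL} says that $D(R)\log R$ is nondecreasing, and this does not force $D(R)$ to converge. The planar theorem thus leads to two questions.

\smallskip
\begin{itemize}
\item[(Q1)] Does a solution with natural growth have a unique blow-down, or at least a density at infinity?
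\item[(Q2)] If the blow-down is unique and is a multiple of a plane, is the multiplicity an integer?
\end{itemize}
\smallskip

Positive answers are known for small energy and for minimizers in low dimensions. Sandier-Shafrir \cite{SS} proved that a minimizer in $\R^3$ with $\liminf D(R)<1$ is constant. Pigati-Stern \cite{PS} proved that any solution in $\R^n$ with $\limsup D(R)<1$ is constant. Recently Liu-Zhao \cite[Proposition 2.2]{LZ} showed that for minimizers in $\R^3$ and $\R^4$ with $\liminf D(R)<\infty$ the ratio $D(R)$ converges to an integer.

The closest result in the opposite direction is also in \cite{PS}. It concerns limits of $\mu_{R_i}[u_i]$, where the solution is allowed to change with $i$, and states that the possible multiplicities of a plane form the set $\{1\}\cup[2,\infty)$. The non-integer values are produced from the solutions with several helical vortex filaments conjectured by del Pino-Kowalczyk \cite{dPK} and constructed by D\'avila-del Pino-Medina-Rodiac \cite{DDMR}, taking the radius of the helices to be a power of $R_i$. In each one of these solutions the filaments stay at a bounded distance from their axis, so they do not answer (Q1) or (Q2). To our knowledge both questions have remained open. We show that the answer to (Q1) is negative.

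\begin{theorem}\label{th1}
Let $n\ge5$ and $d\ge2$ be integers and let $P\subset\R^n$ be a linear subspace of codimension two. There exists a solution $u$ of \eqref{GL} with natural growth whose blow-downs are exactly the measures
\[
\theta\,\HP,\qquad d\le\theta\le d^2 .
\]
In particular $\liminf_{R\to\infty}D(R)=d$ and $\limsup_{R\to\infty}D(R)=d^2$.
\end{theorem}

The same construction, with other parameters, gives a negative answer to (Q2).

\begin{theorem}\label{th2}
Let $d\ge2$, $N,M\ge1$ and $n\ge 2N+M+2$ be integers, and let $P\subset\R^n$ be a linear subspace of codimension two. There exists a solution $u$ of \eqref{GL} such that
\[
\mu_R[u]\rightharpoonup\frac{Nd+Md^2}{N+M}\;\HP\quad\text{as }R\to\infty .
\]
In particular the multiplicity $10/3$ occurs for all $n\ge6$, and each rational number $\theta>2$ occurs for all sufficiently large $n$.
\end{theorem}

By the result of \cite{PS} quoted above, a nontrivial interval of multiplicities cannot extend below $2$. This lower bound is attained in Theorem \ref{th1}. The theorem also rules out any asymptotic monotonicity formula for $D(R)$, in either direction, valid for all solutions when $n\ge5$. We stress that it is the multiplicity which varies, while the supporting plane is fixed. Our method does not apply to (Q1) for $n=3,4$, or to (Q2) for $n=3,4,5$.

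It is interesting to compare with other geometric problems. Tangent cones of minimal submanifolds and tangent maps of minimizing harmonic maps into analytic targets are unique when they have a smooth link and multiplicity one \cite{Si1}. Uniqueness may fail for harmonic maps into smooth targets \cite{Wh}, and at infinity for Ricci-flat manifolds \cite{Ha}. For minimal submanifolds and harmonic maps, however, all tangent objects at a given point have the same density.

\medskip
Let us describe the construction in $\R^5$. We write points as $(z,w,t)\in\C\times\C\times\R$, let $P=\{z=0\}$, and look for solutions such that
\begin{equation}\label{intro-sym}
u(e^{2\pi i\alpha}z,\,e^{2\pi i\beta}w,\,t+1)=e^{2\pi id\alpha}\,u(z,w,t).
\end{equation}
Invariance under screw motions up to a phase was used in \cite{DDMR}, and screw-invariant solutions of the Allen-Cahn equation were obtained by minimization in \cite{dPMP}. In those works the group is continuous. In \eqref{intro-sym} it is discrete, and it also rotates the plane $P$ within itself.

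Condition \eqref{intro-sym} forces a vortex of total degree $d$ around $P$. This vortex lowers its energy by splitting into $d$ sheets of degree one, but the symmetry makes the sheets wind around $P$. If the winding has wave number $\kappa$, they can only move out to a distance $\rho\approx1/\kappa$. The energy per unit area of $P$ at scale $R$ is then about
\[
\pi\big(d\log\rho+d^2\log(R/\rho)\big),
\]
which is the expression found in \cite{PS} for helical filaments. The new point is that the least wave number allowed by \eqref{intro-sym} at $|w|\approx R$ is of order
\[
\min_{\ell\in\Z}\Big(\frac{|\ell|}{R}+\operatorname{dist}(\alpha-\ell\beta,\Z)\Big).
\]
For suitable Liouville numbers $\alpha,\beta$ this quantity oscillates between $R^{o(1)}$ and $R^{-1+o(1)}$. A related effect is known for the injectivity radius of the quotient of $\R^3$ by an irrational screw motion, see \cite{Mi}.

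We obtain $u$ as a limit of equivariant minimizers in expanding cylinders. The main difficulty is to estimate their energy sharply at scales much smaller than the size of the cylinder. This is done in Proposition \ref{prop:apriori}, by combining a lower bound from Fourier analysis with a comparison argument at the largest scale where the estimate fails. A similar choice of scale appears in the proof of \cite[Proposition 2.2]{LZ}. The two results on \eqref{GL} that we use without proof are stated in the Appendix.

\section{Reduction by discrete screw motions}

We fix integers $d\ge2$ and $N,M\ge1$. Until Section \ref{sec:angles} we take $n=2N+M+2$ and write
\[
\R^n=X\times\R^M,\qquad X=\C\times\C^N,\qquad P=\{z=0\},
\]
with variables $x=(z,w)\in X$ and $t\in\R^M$. The torus $\T^{N+1}$ acts on $X$ by rotating each complex coordinate. A subset of $X$, or a function on $X$, is called \emph{invariant} if it is invariant under this action.

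Given $\alpha,\beta_1,\dots,\beta_N\in\R^M$ and $h\in\Z^M$ we set
\[
g_h(z,w)=\big(e^{2\pi i\alpha\cdot h}z,\ e^{2\pi i\beta_1\cdot h}w_1,\dots,e^{2\pi i\beta_N\cdot h}w_N\big),\qquad S_h(x,t)=(g_hx,\,t+h).
\]

\begin{definition}
Let $A\subset X$ be invariant. A map $u:A\times\R^M\to\C$ is equivariant if
\[
u\circ S_h=e^{2\pi id\,\alpha\cdot h}\,u\quad\text{for all }h\in\Z^M .
\]
\end{definition}

The basic example is $U(z)=(z/|z|)^d$. The energy density of an equivariant map is preserved by all $S_h$, and we denote its energy per period by
\[
F(u,A)=\int_{A\times I}e(u),\qquad I=(0,1)^M .
\]
We write $\Omega_R$ for the ball of radius $R$ in $X$ centered at the origin, and we use throughout the abbreviation
\[
\Lambda=\log R .
\]

For $\ell\in\Z^N$ let $\ell\cdot\beta=\sum_k\ell_k\beta_k\in\R^M$. For $j\in\Z$ we define the wave number
\begin{equation}\label{kappa}
\kappa_j(R)=\min\Big\{\Big(\frac{|\ell|^2}{R^2}+4\pi^2|\xi|^2\Big)^{1/2}:\ \ell\in\Z^N,\ \xi\in\R^M,\ \xi+\ell\cdot\beta-j\alpha\in\Z^M\Big\},
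\end{equation}
and we let
\[
\kappa_*(R)=\min_{1\le j\le\Lambda^2}\kappa_j(R).
\]
Note that $\kappa_0=0$, $\kappa_{-j}=\kappa_j\le\pi\sqrt M$ and
\begin{equation}\label{slow}
a^{-1}\kappa_j(R)\le\kappa_j(aR)\le\kappa_j(R)\quad\text{for }a\ge1 .
\end{equation}

\begin{definition}
We say that $(\alpha,\beta)$ is admissible if
\begin{gather}
j\alpha-\ell\cdot\beta\notin\Z^M\quad\text{for all }(j,\ell)\in\Z^{1+N}\setminus\{0\},\label{H0}\\
R\,\kappa_*(R)\ge\Lambda^4\quad\text{for all large }R,\label{H1}\\
\log\kappa_*(R)=\log\kappa_1(R)+o(\Lambda)\quad\text{as }R\to\infty.\label{H2}
\end{gather}
\end{definition}

For admissible $(\alpha,\beta)$ we set
\begin{equation}\label{theta}
\gamma(R)=-\frac{\log\kappa_1(R)}{\log R},\qquad \theta(R)=d\,\gamma(R)+d^2\big(1-\gamma(R)\big).
\end{equation}
Since $1/R\le\kappa_1(R)\le\pi\sqrt M$ for large $R$, all limit points of $\theta(R)$ lie in $[d,d^2]$. By \eqref{slow} the function $\theta(R)$ is continuous, and
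\begin{equation}\label{slowtheta}
\theta(aR)-\theta(R)\to0\quad\text{as }R\to\infty,\ \text{locally uniformly in }a\in(0,\infty).
\end{equation}
Both theorems are consequences of the following result.

\begin{proposition}\label{prop:main}
If $(\alpha,\beta)$ is admissible, there exists an equivariant solution $u$ of \eqref{GL} such that
\[
\mu_R[u]-\theta(R)\,\HP\rightharpoonup0\quad\text{as }R\to\infty .
\]
\end{proposition}

The proof is completed in \S\ref{sec:proofmain}. Until then an admissible pair $(\alpha,\beta)$ is fixed. We first record what equivariance implies for limits of the measures \eqref{muR}.

\begin{lemma}\label{lem:limit}
Let $R_i\to\infty$ and $L_i/R_i\to\infty$. Let $u_i$ be equivariant maps on $\Omega_{L_i}\times\R^M$ with $F(u_i,\Omega_{aR_i})=O(R_i^{2N}\log R_i)$ for each $a>0$. Then, along a subsequence, $\mu_{R_i}[u_i]\rightharpoonup\nu\otimes\dif t$, where $\nu$ is an invariant Radon measure on $X$, and
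\begin{equation}\label{nu}
\int_X\chi\dif\nu=\lim_{i\to\infty}\frac1{\pi R_i^{2N}\log R_i}\int_{X\times I}\chi(x/R_i)\,e(u_i)
\end{equation}
for every invariant $\chi\in C_c(X)$.
\end{lemma}

\begin{proof}
For invariant $\chi$ the function $t\mapsto\int_X\chi(x/R_i)e(u_i)\dif x$ is $\Z^M$-periodic. Hence the measures $\mu_{R_i}[u_i]$ are locally bounded, and a subsequence converges to some $\mu$.

By \eqref{H0} and Kronecker's theorem, the rotations $g_h$ are dense in $\T^{N+1}$. So for each $\varepsilon>0$ there is a finite set $H\subset\Z^M$ such that $\{g_h:h\in h_0+H\}$ is $\varepsilon$-dense for every $h_0\in\Z^M$. Given $g\in\T^{N+1}$ and $\tau\in\R^M$, we can therefore find $h_i$ with $g_{h_i}\to g$ and $h_i/R_i\to\tau$. The measure $\mu_{R_i}[u_i]$ is preserved by $(x,t)\mapsto(g_{h_i}x,t+h_i/R_i)$, so $\mu$ is preserved by $(x,t)\mapsto(gx,t+\tau)$. Thus $\mu=\nu\otimes\dif t$ with $\nu$ invariant. To get \eqref{nu} we test with $\chi(x)\zeta(t)$, where $\zeta\in C_c(\R^M)$ has integral one, and use the periodicity above.
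\end{proof}

\section{Energy of the approximate solution}

Our approximate solution has $d$ sheets which wind around $P$ with the wave number $\kappa_1(R)$. We pinch them onto $P$ at the boundary of the domain, and also at the points where the winding is singular.

\begin{proposition}\label{prop:upper}
Let $R$ be large and $R/2\le r\le R$. There is an equivariant map $v$ on $\{|z|<R,\ |w|<r\}\times\R^M$, of class $H^1$ on bounded sets, such that $|v|\le1$,
\[
v=U\quad\text{for }|z|\ge R/\Lambda\ \text{ and on }\ \{|w|=r\},
\]
and
\begin{equation}\label{upper}
F\big(v,\{|z|<R,\ |w|<r\}\big)\le\pi\omega_{2N}\,r^{2N}\,\theta(R)\,\Lambda+CR^{2N}\log\Lambda .
\end{equation}
\end{proposition}

\begin{proof}
Let $(\ell,\xi)$ realize the minimum $\kappa_1=\kappa_1(R)$ in \eqref{kappa}. We define
\[
\Phi(w,t)=e^{2\pi i\xi\cdot t}\prod_{k=1}^N\Big(\frac{w_k}{|w_k|}\Big)^{\ell_k},\qquad
\lambda(w)=\frac1R\min\big\{|w_1|,\dots,|w_N|,\,r-|w|\big\}\le 1.
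\]
Then $\Phi\circ S_h=e^{2\pi i\alpha\cdot h}\Phi$ and
\begin{equation}\label{gradPhi}
\lambda|\nabla\Phi|\le\kappa_1,\qquad|\nabla\lambda|\le 1/R\le\kappa_1 .
\end{equation}
Let $\rho=\max\{1,(\kappa_1\Lambda)^{-1}\}$. By \eqref{H1} we have $\rho\le R/\Lambda$, and
\begin{equation}\label{logrho}
\log\rho=\gamma(R)\Lambda+O(\log\Lambda).
\end{equation}
Let $W_\rho$ be the planar minimizer of Lemma \ref{lem:BBH}, extended by $U$ for $|z|\ge\rho$. We set
\[
v(z,w,t)=\Phi^d\,W_\rho\big(\overline\Phi z/\lambda\big).
\]
This map is equivariant, and it equals $U$ for $|z|\ge\rho\lambda(w)$. It is bounded, and locally Lipschitz away from the set $\{z=0,\ \lambda=0\}$, whose codimension is at least three. So it only remains to estimate its energy.

Fix $y=(w,t)$ with $\lambda(w)>0$ and use the variable $\zeta=\overline\Phi z/\lambda$. Since $\lambda\le1$, Lemma \ref{lem:BBH} gives
\[
\int_{|z|<R}\Big(\frac12|\nabla_zv|^2+\frac14(1-|v|^2)^2\Big)\dif z\le\pi d\log\rho+C+\pi d^2\log\frac{R}{\rho\lambda}.
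\]
The derivative $\nabla_yv$ vanishes for $|\zeta|>\rho$. For $|\zeta|<\rho$ we have by \eqref{gradPhi}
\[
|\nabla_yv|\le d\,|\nabla\Phi|+|\zeta|\,|\nabla W_\rho(\zeta)|\Big(|\nabla\Phi|+\frac{|\nabla\lambda|}\lambda\Big)\le\frac{\kappa_1}\lambda\big(d+2\rho|\nabla W_\rho(\zeta)|\big).
\]
Hence, by the choice of $\rho$,
\[
\int_{|z|<R}|\nabla_yv|^2\dif z\le C\kappa_1^2\rho^2(1+\log\rho)\le C .
\]
We now integrate in $y$. Since $\int_{|w|<r}\log(1/\lambda)\dif w\le CR^{2N}$, estimate \eqref{upper} follows from \eqref{logrho} and \eqref{theta}.
\end{proof}

\section{A lower bound for equivariant maps}

In this section we show that no equivariant map does better than $v$ at main order. No boundary condition is needed, because the symmetry itself determines the degree.

Fix $w\in\C^N$ with all coordinates different from zero. For $s>0$ we denote by $\langle f\rangle_s$ the average of a function $f$ over the set
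\[
\{(z,w',t):\ |z|=s,\ \ |w'_k|=|w_k|\text{ for all }k,\ \ t\in I\}.
\]
We let
\[
G_R(u,w)=\int_0^{R/\Lambda}\langle e(u)\rangle_s\,2\pi s\dif s .
\]
If $B\subset\C^N$ is preserved by the rotations of all coordinates, then
\begin{equation}\label{FG}
F\big(u,\{|z|<R/\Lambda\}\times B\big)=\int_BG_R(u,w)\dif w .
\end{equation}

\begin{proposition}\label{prop:lower}
Fix $a\ge1$. Let $|w|\le aR$ and let $u$ be an equivariant map with $|u|\le1$, smooth near the set over which $G_R(u,w)$ is computed. Then
\[
G_R(u,w)\ge\pi\big(\theta(R)-o(1)\big)\Lambda ,
\]
where $o(1)\to0$ as $R\to\infty$, uniformly in $u$ and $w$.
\end{proposition}

\begin{proof}
We may assume that $G_R(u,w)\le\pi(d^2+1)\Lambda$. Let $s_0=\Lambda^2/\kappa_*(R)$. Then $s_0\ge c\Lambda^2$, and $\Lambda s_0\le R/\Lambda$ by \eqref{H1}. By the mean value theorem there is $\sigma\in[s_0,\Lambda s_0]$ such that
\begin{equation}\label{K}
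K:=\sigma^2\langle e(u)\rangle_\sigma\le\frac{C\Lambda}{\log\Lambda}.
\end{equation}
By \eqref{H2},
\begin{equation}\label{logsigma}
\log\sigma=\gamma(R)\Lambda+o(\Lambda).
\end{equation}

\medskip
\noindent{\it Step 1:} A Fourier inequality.

\noindent We write $z=se^{i\varphi}$ and $w'_k=|w_k|e^{i\vartheta_k}$, and expand
\[
u=\sum_{p\in\Z}u_p(s,\vartheta,t)\,e^{ip\varphi},\qquad u_p=\sum_{\ell\in\Z^N}u_{p,\ell}(s,t)\,e^{i\ell\cdot\vartheta}.
\]
Equivariance means that $u_{p,\ell}(s,t+h)=e^{2\pi i((d-p)\alpha-\ell\cdot\beta)\cdot h}u_{p,\ell}(s,t)$. Thus $u_{p,\ell}$ has an expansion in the functions $e^{2\pi i\xi\cdot t}$ with $\xi+\ell\cdot\beta-(d-p)\alpha\in\Z^M$, which are orthonormal on $I$. Since $|w_k|\le aR$, Parseval's identity and \eqref{kappa} give
\begin{equation}\label{fourier}
s^2\langle|\nabla u|^2\rangle_s\ge\sum_{p\in\Z}m_p\,\langle|u_p|^2\rangle_s,\qquad m_p=p^2+\frac{s^2}{a^2}\,\kappa_{d-p}(R)^2 .
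\end{equation}
For $s\ge s_0$ we have
\begin{equation}\label{mp}
m_p\ge p^2+\Lambda^4/a^2\quad\text{whenever }1\le|p-d|\le\Lambda^2 .
\end{equation}

\medskip
\noindent{\it Step 2:} Estimate in the region $|z|>\sigma$.

\noindent For $R$ large and $s\ge s_0$, \eqref{mp} shows that $m_p\ge d^2$ for all $p$. Therefore
\[
\langle e(u)\rangle_s\ge\Big\langle\frac{d^2}{2s^2}|u|^2+\frac14(1-|u|^2)^2\Big\rangle_s\ge\frac{d^2}{2s^2}-\frac{d^4}{4s^4},
\]
and
\begin{equation}\label{outer}
\int_\sigma^{R/\Lambda}\langle e(u)\rangle_s\,2\pi s\dif s\ge\pi d^2\log\frac R{\Lambda\sigma}-C .
\end{equation}

\medskip
\noindent{\it Step 3:} Estimate in the region $|z|<\sigma$.

\noindent Take $s=\sigma$. By \eqref{mp},
\[
\sum_{p\ne d}\frac1{m_p}\le\sum_{p\in\Z}\frac1{p^2+\Lambda^4/a^2}+\sum_{|p-d|>\Lambda^2}\frac1{p^2}\le\frac C{\Lambda^2}.
\]
The Cauchy-Schwarz inequality, \eqref{fourier} and \eqref{K} then yield
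\begin{equation}\label{othermodes}
\Big\langle\Big(\sum_{p\ne d}|u_p|\Big)^2\Big\rangle_\sigma\le\frac{CK}{\Lambda^2}=o(1).
\end{equation}
We call $(\vartheta,t)$ \emph{good} if $\sum_{p\ne d}|u_p|\le\frac18$ and $|u_d|\ge\frac34$ at $(\sigma,\vartheta,t)$. By \eqref{othermodes} the first condition fails on a fraction $o(1)$ of the parameters. If the first holds and the second fails, then $|u|\le\frac78$ on the whole circle $|z|=\sigma$. This also happens only on a fraction $o(1)$, because $\langle(1-|u|^2)^2\rangle_\sigma\le4K/\sigma^2=o(1)$. Hence the good parameters form a fraction $1-o(1)$.

Fix a good parameter, and let $k=k(\vartheta,t)$ be $\sigma^2$ times the average of $e(u)$ over the circle $|z|=\sigma$. On this circle $u=c\,\varrho\,e^{i\psi}U$, where $c$ is a constant of modulus one, $\frac58\le\varrho\le1$ and $|\psi|\le\pi/2$. We extend the planar map $u|_{\{|z|\le\sigma\}}$ to $\sigma\le|z|\le2\sigma$ by interpolating, linearly in $|z|$, from $\varrho$ to $1$ and from $\psi$ to $0$. The energy in this annulus is at most $C(1+k)$, and the new boundary value is $cU$. By Lemma \ref{lem:BBH},
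\[
\int_{|z|<\sigma}e(u)\dif z\ge\pi d\log\sigma-C(1+k).
\]
The average of $k$ over all parameters is $K$, so that
\begin{equation}\label{inner}
\int_0^\sigma\langle e(u)\rangle_s\,2\pi s\dif s\ge(1-o(1))\,\pi d\log\sigma-C(1+K).
\end{equation}
We conclude by adding \eqref{outer} and \eqref{inner} and using \eqref{K}, \eqref{logsigma} and \eqref{theta}.
\end{proof}

\begin{lemma}\label{lem:lowermeasure}
In Lemma \ref{lem:limit}, assume in addition that the maps $u_i$ are smooth, that $|u_i|\le1$ and that $\theta(R_i)\to\theta$. Then $\nu\otimes\dif t\ge\theta\,\HP$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c(X)$ be nonnegative and invariant. We restrict the integral in \eqref{nu} to $|z|<R_i/\log R_i$. Proposition \ref{prop:lower} and the uniform continuity of $\chi$ give $\int\chi\dif\nu\ge\theta\int_{\C^N}\chi(0,w)\dif w$. Neither side changes when a test function is averaged over $\T^{N+1}$, so the inequality holds for all nonnegative $\chi\in C_c(X)$.
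\end{proof}

\section{The problem in bounded cylinders}

For $L$ large let $v_L$ be the map of Proposition \ref{prop:upper} with $r=R=L$. We minimize $F(\cdot,\Omega_L)$ among equivariant maps of class $H^1$ on bounded sets which agree with $v_L$ on $\partial\Omega_L\times\R^M$. The direct method gives a minimizer $u_L$, and by truncation we may assume that $|u_L|\le1$. A test function supported in a ball of radius less than $\frac12$ extends in a unique way to an equivariant variation supported in the images of that ball. Hence $u_L$ is a smooth solution of \eqref{GL} in $\Omega_L\times\R^M$.

We compare its energy with the expected value through the excess
\[
\mathcal E(u,R)=\frac{F(u,\Omega_R)}{\pi\omega_{2N}R^{2N}\log R}-\theta(R).
\]
Proposition \ref{prop:upper} shows that
\begin{equation}\label{top}
\limsup_{L\to\infty}\mathcal E(u_L,L)\le0 .
\end{equation}
The aim of this section is to carry this bound down to scales which do not depend on $L$.

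\begin{proposition}\label{prop:apriori}
For every $\eta>0$ there exists $R_\eta$ such that
\[
\mathcal E(u_L,R)\le\eta\quad\text{whenever }R_\eta\le R\le L .
\]
\end{proposition}

The proof is given in \S\ref{sec:proofapriori}, after a preliminary lemma.

\subsection{A comparison argument}

\begin{lemma}\label{lem:comparison}
Let $R_i\to\infty$, $L_i/R_i\to\infty$ and $\theta(R_i)\to\theta$. If $\mu_{R_i}[u_{L_i}]\rightharpoonup\theta'\,\HP$ for a constant $\theta'$, then $\theta'\le\theta$.
\end{lemma}

\begin{proof}
We write $u=u_{L_i}$ and $R=R_i$, and fix $0<\delta<\frac14$. The constants $C$ below do not depend on $\delta$, while the terms $O(\cdot)$ and $o(\cdot)$, which refer to $i\to\infty$, may. Let
\[
A=\{\delta R<|z|<3\delta R,\ |w|<2R\},\qquad Z_r=\{|z|<2\delta R,\ |w|<r\}.
\]
By \eqref{nu}, Lemma \ref{lem:compactness} and equivariance we have, along a subsequence,
\begin{equation}\label{inA}
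F(u,A)=o(R^{2N}\Lambda),\qquad|u|>\tfrac12\ \text{ in }A\times\R^M .
\end{equation}

\medskip
\noindent{\it Step 1:} The phase of $u$ away from $P$.

\noindent The set $A\times\R^M$ has the homotopy type of a circle, so we can write there
\[
u=\varrho\,e^{i\psi}(z/|z|)^p
\]
with $\varrho=|u|$, $p\in\Z$ and $\psi$ smooth and real valued. We claim that $p=d$ and $\psi\circ S_h=\psi$ for all $h$.

By equivariance $\psi\circ S_h-\psi$ is a constant, congruent to $2\pi(d-p)\alpha\cdot h$ modulo $2\pi$ and additive in $h$. Hence
\[
\psi\circ S_h-\psi=2\pi\xi\cdot h\quad\text{for some }\xi\in(d-p)\alpha+\Z^M .
\]
Since $A$ is invariant, the average of $\psi(\cdot,t)$ over $A$ increases by $2\pi\xi\cdot h$ when $t$ is replaced by $t+h$. Thus $2\pi\xi$ is the average of $\nabla_t\psi$ over $A\times I$. In the same way $p$ is the average of $p+\partial_\varphi\psi$, where $\varphi=\arg z$. We have $|\nabla_t\psi|\le2|\nabla u|$ and $|p+\partial_\varphi\psi|\le2|z||\nabla u|$, and the volume of $A$ is a fixed multiple of $R^{2N+2}$. So \eqref{inA} implies
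\[
p^2+R^2|\xi|^2=o(\Lambda).
\]
If $p\ne d$, then $1\le|d-p|\le\Lambda^2$. Taking $\ell=0$ in \eqref{kappa} we get $R\kappa_*(R)\le2\pi R|\xi|=o(\sqrt\Lambda)$, which contradicts \eqref{H1}. Therefore $p=d$. It follows that $\xi\in\Z^M$, and so $\xi=0$. The claim is proved.

\medskip
\noindent{\it Step 2:} Modification of $u$ in $A$.

\noindent Multiplying $u$ by a constant of modulus one does not affect its minimality in subdomains. We may thus assume that $\psi$ has mean zero on $A\times I$. By \eqref{inA} and the Poincar\'e inequality on this product domain,
\[
\int_{A\times I}\Big(|\nabla\psi|^2+\frac{\psi^2}{R^2}\Big)=o(R^{2N}\Lambda).
\]
Let $\chi\in C_c^\infty(A)$ be invariant, with $0\le\chi\le1$, $|\nabla\chi|=O(1/R)$ and $\chi=1$ on $\{|z|=2\delta R,\ |w|\le R\}$. We define
\[
\tilde u=\big(\varrho+\chi(1-\varrho)\big)\,e^{i(1-\chi)\psi}\,U\quad\text{in }A\times\R^M,
\]
and $\tilde u=u$ elsewhere. By Step 1 this map is equivariant. It satisfies
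\begin{equation}\label{tildeu}
\tilde u=U\ \text{ on }\{|z|=2\delta R,\ |w|\le R\},\qquad F(\tilde u,A)=o(R^{2N}\Lambda).
\end{equation}

\medskip
\noindent{\it Step 3:} Pinching the vortex set of $\tilde u$ onto $P$.

\noindent By hypothesis and \eqref{tildeu}, $F(\tilde u,Z_R\setminus Z_{(1-\delta)R})\le C\delta R^{2N}\Lambda$ for large $i$. So there is $r\in((1-\delta)R,R)$ such that
\begin{equation}\label{slice}
\int_{\{|z|<2\delta R,\ |w|=r\}\times I}e(\tilde u)\le CR^{2N-1}\Lambda .
\end{equation}
On $\{|w|=r\}$ let $q=\tilde u$ for $|z|\le2\delta R$ and $q=U$ for $|z|\ge2\delta R$. We put $r'=r-\delta R\ge R/2$ and define, for $(z,w)\in Z_r\setminus Z_{r'}$,
\[
\hat u(z,w,t)=q\Big(\frac z\lambda,\ \frac{rw}{|w|},\ t\Big),\qquad\lambda=\frac{|w|-r'}{\delta R}.
\]
This map is equivariant. It equals $\tilde u$ on $|w|=r$, and it equals $U$ on $|w|=r'$ and on $|z|=2\delta R$.

In the region $|z|<2\delta R\lambda$ we have $|z||\nabla\lambda|/\lambda\le2$ and $r/|w|\le2$. Hence $e(\hat u)$ is at most $C\lambda^{-2}$ times $e(\tilde u)$ at the corresponding point of $\{|w|=r\}$. The factor $\lambda^{-2}$ is cancelled by the Jacobian of $z\mapsto z/\lambda$, so by \eqref{slice} this region contributes at most $C\delta R^{2N}\Lambda$. In the remaining region $\hat u=U$, which has energy $\pi d^2\log(1/\lambda)$ for each fixed $(w,t)$. Altogether
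\begin{equation}\label{shell}
F(\hat u,Z_r\setminus Z_{r'})\le C\delta R^{2N}\Lambda+O(R^{2N}).
\end{equation}

\medskip
\noindent{\it Step 4:} Conclusion.

\noindent In $Z_{r'}$ we let $\hat u$ be the map of Proposition \ref{prop:upper}, with $r'$ in place of $r$. For large $i$ it equals $U$ on $\partial Z_{r'}$. Outside $Z_r$ we let $\hat u=\tilde u$. The traces match, so $\hat u$ is an equivariant competitor which agrees with $u$ outside $Z_r\cup A$. By minimality, \eqref{upper}, \eqref{tildeu} and \eqref{shell},
\[
F(u,Z_{(1-\delta)R})\le F(\hat u,Z_r\cup A)\le\big(\pi\omega_{2N}\theta+C\delta+o(1)\big)R^{2N}\Lambda .
\]
Letting $i\to\infty$ we find $(1-\delta)^{2N}\theta'\le\theta+C\delta$. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:apriori}}\label{sec:proofapriori}

It is enough to consider $\eta$ so small that
\begin{equation}\label{etasmall}
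2^M\omega_{2N}\,\eta<c_n\,\omega_{n-2},
\end{equation}
where $c_n$ is the constant of Lemma \ref{lem:compactness}. Suppose that the statement fails. By \eqref{top} and the continuity of the excess in $R$, there are $L_i>R_i\to\infty$ such that
\begin{equation}\label{exit}
\mathcal E(u_{L_i},R_i)=\eta,\qquad\mathcal E(u_{L_i},R)\le\eta\quad\text{for }R_i\le R\le L_i .
\end{equation}
We may assume that $\theta(R_i)\to\theta$.

We first show that $L_i/R_i\to\infty$. Otherwise this ratio is bounded along a subsequence. We drop the index $i$. The set $\Omega_L\setminus\Omega_R$ contains $\{|z|<R/\Lambda,\ R<|w|<L-R/\Lambda\}$, so \eqref{FG} and Proposition \ref{prop:lower} give
\[
F(u_L,\Omega_L\setminus\Omega_R)\ge\pi\omega_{2N}(L^{2N}-R^{2N})\,\theta\Lambda-o(R^{2N}\Lambda).
\]
By \eqref{top} and \eqref{slowtheta} we also have $F(u_L,\Omega_L)\le\pi\omega_{2N}L^{2N}\theta\Lambda+o(R^{2N}\Lambda)$. Subtracting, we get $\mathcal E(u_L,R)\le o(1)$, contrary to \eqref{exit}.

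Thanks to \eqref{exit} we can now apply Lemmas \ref{lem:limit}, \ref{lem:lowermeasure} and \ref{lem:compactness}. Along a subsequence,
\[
\mu_{R_i}[u_{L_i}]\rightharpoonup\mu=\nu\otimes\dif t=|V|+f\,\mathcal L^n,\qquad\mu\ge\theta\,\HP .
\]
From \eqref{exit}, \eqref{slowtheta} and \eqref{nu} we obtain
\begin{equation}\label{numass}
\nu(\overline\Omega_1)\ge(\theta+\eta)\,\omega_{2N},\qquad\nu(\Omega_a)\le(\theta+\eta)\,\omega_{2N}\,a^{2N}\quad\text{for }a\ge1 .
\end{equation}
In particular $\int_{B_a}f\le Ca^{n-2}$ for $a\ge1$. Since $f$ is nonnegative and subharmonic, the mean value inequality gives $f=0$.

Let $V_P$ be the varifold of the plane $P$ with multiplicity one. The varifold $V$ is rectifiable, so its tangent plane is $P$ at $|V|$-almost every point of $P$. Hence $V'=V-\theta V_P$ is a nonnegative varifold, and it is stationary. As $B_a\subset\Omega_a\times(-a,a)^M$, \eqref{numass} shows that
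\[
|V'|(B_a)\le2^M\omega_{2N}\,\eta\,a^{n-2}\quad\text{for }a\ge1 .
\]
At a point of $\operatorname{spt}|V|\setminus P$ the density of $V'$ would be at least $c_n$. The monotonicity formula \cite{Si2} at that point, with radius tending to infinity, would then contradict \eqref{etasmall}. Thus $V$ is supported in $P$. By the constancy theorem \cite{Si2}, $\mu=\theta'\,\HP$ for some constant $\theta'$, and \eqref{numass} gives $\theta'=\theta+\eta$. This contradicts Lemma \ref{lem:comparison}. \qed

\subsection{Proof of Proposition \ref{prop:main}}\label{sec:proofmain}

Since $|u_L|\le1$, elliptic estimates give a sequence $L\to\infty$ along which $u_L$ converges in $C^2_{\rm loc}(\R^n)$ to an equivariant solution $u$ of \eqref{GL}. By Proposition \ref{prop:apriori},
\begin{equation}\label{finalexcess}
\limsup_{R\to\infty}\mathcal E(u,R)\le0 .
\end{equation}
Let $R_i\to\infty$ be any sequence. By Lemma \ref{lem:limit} it has a subsequence along which $\theta(R_i)\to\theta$ and $\mu_{R_i}[u]\rightharpoonup\nu\otimes\dif t$. Lemma \ref{lem:lowermeasure} gives $\nu\otimes\dif t\ge\theta\,\HP$. On the other hand \eqref{finalexcess}, \eqref{slowtheta} and \eqref{nu} give $\nu(\Omega_a)\le\theta\,\omega_{2N}a^{2N}$ for all $a>0$. Hence $\nu\otimes\dif t=\theta\,\HP$, and the proposition follows. \qed

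\section{Choosing the angles}\label{sec:angles}

It remains to find admissible pairs for which $\gamma(R)$ has the required behavior. If a solution is extended to a higher dimension as a function independent of the new variables, then $\mu_R[u]$ is replaced by its product with Lebesgue measure. It therefore suffices to prove each theorem in the lowest stated dimension and, after a rotation, for $P=\{z=0\}$. We write $\|\cdot\|$ for the distance to $\Z^M$.

\subsection{Proof of Theorem \ref{th1}}

We take $N=M=1$, so that $n=5$, and set
\[
Q_k=2^{k!},\qquad\alpha=\sum_{k\ge2\text{ even}}\frac1{Q_k},\qquad\beta=\sum_{k\ge1\text{ odd}}\frac1{Q_k}.
\]
In what follows $k$ is a large odd integer. We can write $\alpha=a_k/Q_k+\alpha'$ and $\beta=b_k/Q_k+\beta'$, where $a_k,b_k\in\Z$, $b_k$ is odd, and
\[
\frac1{Q_{k+1}}\le\alpha'\le\frac2{Q_{k+1}},\qquad0<\beta'\le\frac2{Q_{k+2}} .
\]
We claim that
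\begin{equation}\label{dioph}
\|j\alpha-\ell\beta\|\ge\frac1{2Q_{k+1}}\qquad\text{if}\quad1\le|j|\le\frac{Q_{k+1}}{8Q_k}\quad\text{and}\quad|\ell|\le\frac{Q_{k+2}}{4Q_{k+1}} .
\end{equation}
Indeed, for such $j$ and $\ell$ we have $\frac1{2Q_{k+1}}\le|j\alpha'-\ell\beta'|\le\frac1{2Q_k}$. So the distance from $j\alpha-\ell\beta$ to $Q_k^{-1}\Z$ is already at least $\frac1{2Q_{k+1}}$.

Property \eqref{H0} follows from \eqref{dioph} when $j\ne0$. When $j=0$ it holds because $\beta$ is irrational, its binary expansion not being eventually periodic.

\begin{lemma}\label{lem:liouville}
Let $k$ be odd and large, let $Q_k\le R\le Q_{k+2}$, and put $m(R)=\max\{Q_k/R,\ 1/Q_{k+1}\}$. Then
\[
\frac{m(R)}{4Q_{k-1}}\le\kappa_*(R)\le\kappa_1(R)\le C\,m(R).
\]
\end{lemma}

\begin{proof}
Since $b_k$ is odd, there is $0\le\ell<Q_k$ with $\ell b_k\equiv a_k$ modulo $Q_k$. Using $Q_{k+2}\ge Q_kQ_{k+1}$ we get $\|\alpha-\ell\beta\|\le\alpha'+\ell\beta'\le4/Q_{k+1}$. This gives the upper bound.

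For the lower bound let $1\le j\le\Lambda^2$. As $\Lambda\le(k+2)!$, the restriction on $j$ in \eqref{dioph} is satisfied both for $k$ and for $k-2$. We show that for every $\ell\in\Z$ one of the numbers $|\ell|/R$ and $\|j\alpha-\ell\beta\|$ is at least $m(R)/(4Q_{k-1})$.

If $|\ell|\le Q_k/(4Q_{k-1})$, then \eqref{dioph} for $k-2$ gives $\|j\alpha-\ell\beta\|\ge1/(2Q_{k-1})$. This suffices because $m(R)\le1$.

If $Q_k/(4Q_{k-1})<|\ell|\le Q_{k+2}/(4Q_{k+1})$, then $|\ell|/R\ge Q_k/(4Q_{k-1}R)$ and, by \eqref{dioph}, $\|j\alpha-\ell\beta\|\ge1/(2Q_{k+1})$.

If $|\ell|>Q_{k+2}/(4Q_{k+1})$, then $|\ell|/R\ge m(R)/4$, because $Q_{k+2}\ge R$ and $Q_{k+2}\ge Q_kQ_{k+1}$.
\end{proof}

For $R$ as in the lemma we have $R\kappa_*(R)\ge Q_k/(4Q_{k-1})\ge((k+2)!)^4\ge\Lambda^4$, which is \eqref{H1}. Also
\[
0\le\log\frac{\kappa_1(R)}{\kappa_*(R)}\le C+\log Q_{k-1}\le C+\frac\Lambda k,
\]
which gives \eqref{H2}. Thus $(\alpha,\beta)$ is admissible. Moreover
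\[
\frac1{4Q_{k-1}}\le\kappa_1(Q_k)\le\pi,\qquad\frac1{Q_{k+1}}\le\kappa_1(Q_{k+1})\le\frac{CQ_k}{Q_{k+1}} .
\]
Hence $\gamma(Q_k)\to0$ and $\gamma(Q_{k+1})\to1$ as $k\to\infty$ through odd values, that is,
\[
\theta(Q_k)\to d^2,\qquad\theta(Q_{k+1})\to d .
\]
Since $\theta(R)$ is continuous, its set of limit points is the whole interval $[d,d^2]$. The solution given by Proposition \ref{prop:main} therefore has the stated blow-downs. Finally, $\HP$ gives no mass to $\partial B_1$, so $D(R)-\theta(R)\to0$. \qed

\subsection{Proof of Theorem \ref{th2}}

Here almost every choice of angles works. The argument is the usual first and second moment method of metric Diophantine approximation. Let $\alpha,\beta_1,\dots,\beta_N$ be independent and uniformly distributed in $\R^M/\Z^M$. For $(j,\ell)\ne0$ the point $j\alpha-\ell\cdot\beta$ is uniformly distributed, so \eqref{H0} holds almost surely. We put
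\[
\gamma=\frac N{N+M},\qquad\text{so that}\qquad N(1-\gamma)=M\gamma,
\]
and fix $0<\tau<\min\{\gamma,1-\gamma\}$.

If $\kappa_*(R)\le R^{-\gamma-\tau}$, then $\|j\alpha-\ell\cdot\beta\|\le R^{-\gamma-\tau}$ for some $1\le j\le\Lambda^2$ and $|\ell|\le R^{1-\gamma-\tau}$. The probability of this event is at most
\[
C\Lambda^2R^{N(1-\gamma-\tau)}R^{-M(\gamma+\tau)}=C\Lambda^2R^{-(N+M)\tau}.
\]

Next let $Y$ be the number of $\ell\in\Z^N$ with $|\ell|\le R^{1-\gamma+\tau}$ and $\|\alpha-\ell\cdot\beta\|\le R^{-\gamma+\tau}$. Its expectation is at least $cR^{(N+M)\tau}$. For $\ell\ne\ell'$ the map
\[
(\alpha,\beta)\mapsto(\alpha-\ell\cdot\beta,\ \alpha-\ell'\cdot\beta)
\]
is a surjective homomorphism of tori, so its two components are independent. The variance of $Y$ is then at most its expectation. By Chebyshev's inequality, $Y=0$ has probability at most $CR^{-(N+M)\tau}$. If $Y\ne0$, then $\kappa_1(R)\le CR^{-\gamma+\tau}$.

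Both probabilities are summable along $R=2^k$, and $\kappa_*$ and $\kappa_1$ are nonincreasing in $R$. We apply the Borel-Cantelli lemma for a sequence $\tau\to0$ and find that, almost surely,
\[
\kappa_*(R)=R^{-\gamma+o(1)},\qquad\kappa_1(R)=R^{-\gamma+o(1)} .
\]
Since $\gamma<1$, such a pair is admissible, and
\[
\theta(R)\to d\gamma+d^2(1-\gamma)=\frac{Nd+Md^2}{N+M}.
\]
Proposition \ref{prop:main} gives the required solution.

The value $10/3$ corresponds to $d=2$, $N=1$, $M=2$, for which $2N+M+2=6$. If $\theta>2$ is rational, we choose $d$ with $d<\theta<d^2$, and then $N,M\ge1$ with $N/(N+M)=(d^2-\theta)/(d^2-d)$. \qed

\appendix
\section{Known results on the Ginzburg-Landau energy}

The first result is the energy expansion of Bethuel-Brezis-H\'elein \cite[Chapters III and V]{BBH}, written for a disc of radius $\rho=1/\varepsilon$.

\begin{lemma}\label{lem:BBH}
Let $d\ge1$. For each $\rho\ge1$ the planar energy $E(\cdot,\{|z|<\rho\})$ has a minimizer $W_\rho$ among the $H^1$ maps equal to $(z/|z|)^d$ on the boundary. It is smooth on the closed disc, $|W_\rho|\le1$, and
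\[
\big|E(W_\rho,\{|z|<\rho\})-\pi d\log\rho\big|\le C,
\]
where $C$ depends only on $d$.
\end{lemma}

The second is the compactness theorem of \cite{LR2,BBO}. We use it in the local form given in \cite[Theorem 1.1]{PS}, applied to $u_i(R_i\,\cdot)$ with $\varepsilon=1/R_i$.

\begin{lemma}\label{lem:compactness}
Let $n\ge3$, $R_i\to\infty$ and $L_i/R_i\to\infty$. Let $u_i$ solve \eqref{GL} in $B_{L_i}$, and assume that the measures $\mu_{R_i}[u_i]$ are locally bounded. Then, along a subsequence,
\[
\mu_{R_i}[u_i]\rightharpoonup|V|+f\,\mathcal L^n\quad\text{in }\R^n,
\]
and the following properties hold.
\begin{itemize}
\item[1)] $V$ is a stationary rectifiable $(n-2)$-varifold. Its density on its support is bounded below by a constant $c_n>0$ which depends only on $n$.
\item[2)] The function $f$ is smooth, nonnegative and subharmonic.
\item[3)] If $K$ is compact and disjoint from $\operatorname{spt}|V|$, then $|u_i(R_i\,\cdot)|>\frac12$ on $K$ for large $i$.
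\end{itemize}
\end{lemma}

The subharmonicity in 2) comes from \cite[Section 2.1]{PS}, where it is shown that locally $2\pi f$ is the squared norm of a harmonic one-form.

\end{document}
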